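\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}\DeclareMathOperator{\tr}{tr}

\title[Growth of Sobolev norms on closed manifolds]
{Growth of Sobolev norms for the $\phi^4$ and sine-Gordon equations on an arbitrary closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

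\begin{document}

\begin{abstract}
On every closed Riemannian manifold, and for almost every mass, the $\phi^4$ equation has
smooth solutions whose high Sobolev norms pass from $1/K$ to $K$ in a time polynomial in $K$.
The same holds for the sine-Gordon equation in dimension at least two.
No assumption is made on the geodesic flow or on the spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $d$.
We study the real wave equation
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u+m^2f(u)=0,\qquad (t,x)\in\R\times M,
\end{equation}
where $m>0$ and
\[
f(u)=u^3-u\quad(\phi^4\text{ equation})\qquad\text{or}\qquad
f(u)=-\sin u\quad(\text{sine-Gordon equation}).
\]
The usual form of the second equation is recovered by shifting $u$ by $\pi$.
Write $\la\cdot\ra$ for the mean over $M$. Equation \eqref{NLW} is Hamiltonian, and its energy
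gives a bound for
\[
\cN_s(t)=\|u(t)-\la u(t)\ra\|_{H^s}+\|\partial_tu(t)\|_{H^{s-1}}
\]
when $s=1$. We remove the mean because, for sine-Gordon, it can drift for trivial reasons.

Whether the higher norms of a Hamiltonian PDE on a compact manifold are also controlled by the
initial datum is a basic question of weak turbulence, put forward in particular by
Bourgain \cite{Bo}. For \eqref{NLW} we show that they are not, whatever the manifold.

\begin{theorem}\label{main}
There are constants $s_0$ and $C_0$, depending only on $d$, with the following property.
Let $(M,g)$ be as above, with $d\ge2$ in the sine-Gordon case. For almost every $m>0$ there is a
finite dimensional space $W\subset C^\infty(M)$ such that, for every large $K$, equation
\eqref{NLW} has a smooth solution on an interval $[0,T]$, $T\le K^{C_0}$, with
$u(0),\partial_tu(0)\in W$ and
\[
\|u(0)\|_{H^{s_0}}+\|\partial_tu(0)\|_{H^{s_0-1}}\le\frac1K,\qquad \cN_{s_0}(T)\ge K .
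\]
\end{theorem}

Since $W$ does not depend on $K$, these data tend to zero in $C^\infty$. Hence for $s\ge s_0$
there is no $C^\infty$ neighborhood of the origin on which $\sup_t\cN_s(t)$ is bounded.

Growth from arbitrarily small to arbitrarily large size was obtained for the cubic NLS on $\T^2$ by
Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, and time estimates were given by Guardia
and Kaloshin \cite{GK}. Chen recently constructed unbounded orbits for that equation \cite{Ch1} and
for the half-wave equation on the circle \cite{Ch2}. For wave equations, exchanges of energy on tori
are studied in \cite{Gi,GGMP}, and Kehle and Moschidis \cite{KM} proved inflation of high norms for a
quasilinear equation on Schwarzschild--AdS. These constructions use the symmetries of the space to find
resonances. To our knowledge, Theorem \ref{main} is the first result of this type that holds on an
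arbitrary closed manifold.

The closest works are those of Gr\'ebert, J\'ez\'equel and Thomann on the $\phi^4$ equation, for
$d\le3$ and $m^2$ below the first nonzero eigenvalue. The origin is then a saddle-center with a
homoclinic loop independent of $x$. They construct solutions which follow this loop once \cite{GJT1},
and they prove stability of the nearby periodic orbits over logarithmic times \cite{GJT2}. We need
to follow the loops a polynomial number of times and to control their cumulated effect.

Theorem \ref{main} has three limitations. The solution depends on $K$, so we do not obtain an
unbounded orbit. The index $s_0$ is large and we do not compute it. Finally, the proof uses the
hyperbolicity of the origin and says nothing about the stable equilibria, near which small
smooth solutions are controlled for very long times on every manifold \cite{BBGI}.

\medskip

The proof is a form of Arnold's mechanism \cite{Ar}. Two spatially constant separatrices leave each
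saddle. They are reflectionless, so at the linear level a passage along one of them only changes the
phases of the oscillating modes. At the next order it acts on these modes through a cubic Hamiltonian
$\pm F$, the Melnikov potential. We use the times and the signs of the passages as controls, in the
spirit of the scattering map approach to diffusion \cite{DLS,GLS}. The oscillating modes play three roles:
\begin{itemize}
\item three \emph{clock} modes determine the times at which a passage is possible;
\item finitely many smaller \emph{pump} modes act as a potential;
\item a still smaller \emph{probe} is carried by this potential to high frequencies.
\end{itemize}
In Section \ref{abs} we show how to choose the passages so that, on average, only the action of the
pumps on the probe survives. A commutator identity then forces the probe to escape, and this replaces
the search for resonances. In Section \ref{sep} we realize the passages by a true solution.
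The hypotheses are checked in Section \ref{app} and Appendix \ref{nonres}.

\medskip

Let us finally explain the exception in Theorem \ref{main}. At high frequency, a pump with profile
$\psi$ yields a control operator with symbol
\begin{equation}\label{symb}
b_\psi=|\xi|^{-1}X\big(-\Delta\psi+\gamma X^2\psi\big),
\end{equation}
where $X$ generates the unit speed geodesic flow, $\gamma=3$ for $\phi^4$ and $\gamma=1$ for
sine-Gordon. This symbol vanishes for all $\psi$ exactly when $\gamma=d=1$, that is, for the
integrable sine-Gordon equation on the circle.

\section{An abstract transfer theorem}\label{abs}

\subsection{Setting}\

\noindent{\bf Phase space.}
Let $\cL$ be a countably infinite set and let $\om_j\ge c>0$, $j\in\cL$, be frequencies.
On $Z=\ell^2(\cL;\C)$, with norm $|\cdot|$, let $\Om=\operatorname{diag}(\om_j)$ and let $S$ be a
diagonal unitary operator. The spectral projectors of $\Om$ are denoted $\Pi_{\le N}$, $\Pi_{>N}$,
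and $Z_N=\Pi_{\le N}Z$.

\smallskip
\noindent{\bf Hamiltonian functions.}
For a real function $G$ we set $X_G=i\partial_{\bar z}G$ and
$\dot G(z)=\frac{d}{dt}G(e^{it\Om}z)|_{t=0}$. A monomial $z^\alpha$ in $z,\bar z$ has a frequency
$\om_\alpha$, defined by $(e^{it\Om}z)^\alpha=e^{it\om_\alpha}z^\alpha$.
We fix a real cubic form $F$ on the finitely supported sequences.

\smallskip
\noindent{\bf Constants.}
The parameter $N$ is large and the constants $c,C$ do not depend on it. In expressions such as $N^C$,
the exponent depends only on the numbers $d,d_1$ below. It may change from line to line.

\subsection{Hypotheses}\

\noindent{\bf Hypothesis A0} (polynomial bounds).
The dimension of $Z_N$ and the coefficients of $F|_{Z_N}$ are $O(N^d)$.

\smallskip
\noindent{\bf Hypothesis A1} (non resonance).
There is $d_1\ge1$ such that, for all large $H$,
\[
|k_1\om_{j_1}+\dots+k_l\om_{j_l}|\ge H^{-d_1}
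\]
whenever $l\le9$, $\om_{j_i}\le H$, $k_i\in\Z$, $|k_i|\le H$, $k_1\neq0$, and
$|\om_{j_1}-\om_{j_i}|\ge1/H$ for $i\ne1$.

\smallskip
\noindent{\bf Hypothesis A2} (clock).
There is a point $z^*$, supported on three modes with distinct frequencies $\om^*\in\R^3$, such that
$\dot F(z^*)=0$ and $\ddot F(z^*)\ne0$.

\smallskip
By A0, A2 and the implicit function theorem, there are a ball $\cO_N\subset Z_N$ of center $z^*$ and
radius $N^{-C}$, and an analytic function $\tau:\cO_N\to[-1,1]$ with $\tau(z^*)=0$, such that
\begin{equation}\label{crit}
\dot F(e^{i\tau(z)\Om}z)=0,\qquad |\ddot F(e^{i\tau(z)\Om}z)|\ge c .
\end{equation}
The reduced function $\tilde F(z)=F(e^{i\tau(z)\Om}z)$ has derivatives of order at most four bounded by
$N^C$, and
\begin{equation}\label{red}
X_{\tilde F}(z)=e^{-i\tau(z)\Om}X_F(e^{i\tau(z)\Om}z).
\end{equation}
Its Taylor coefficients $\tilde F_\alpha$ at $z^*$ do not depend on $N$. We extend $\tau$ and $\tilde F$
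to $\eps\cO_N$, $\eps>0$, by homogeneity. For matrix entries indexed by $(b,a)$ we always write
$\delta=\om_a-\om_b$.

\smallskip
\noindent{\bf Hypothesis A3} (pumps).
There is a finite set $\cP\subset\cL$ of modes whose frequencies are distinct and larger than those of
the clock, with the following property. Put $\Lambda=\max_{\cP}\om_p$ and $Z^+=\Pi_{>\Lambda}Z$.
There are finitely many vectors $u^l\in\C^{\cP}$ such that the matrices
\begin{equation}\label{Al}
(A_l)_{ba}=\sum_{p\in\cP}u^l_p\,\delta\cosh\tfrac{\pi(\om_p+\delta)}2\;
\partial_{z_p}\partial_{z_a}\partial_{\bar z_b}\tilde F(z^*)
\end{equation}
are bounded on $Z^+$. With $B_l=A_l+A_l^*$, they satisfy
\begin{equation}\label{comm}
\sum_l i\big[e^{-it\Om}B_le^{it\Om},Y_l\big]=\mathrm{Id}+\mathcal K+O(|t|),\qquad |t|\le1,
\end{equation}
in operator norm on $Z^+$. Here $\mathcal K$ is compact, and the $Y_l$ are symmetric operators on the
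rapidly decreasing sequences of $Z^+$, with $\|Y_l\Pi_{\le N}\|\le CN^2$ and
$\|\Pi_{>N}Y_l\Pi_{\le N/2}\|\to0$.

\subsection{Statement and proof}

\begin{theorem}\label{transfer}
Assume A0--A3. There is a power $P=N^{C}\ge N$ with the following property. Fix $A\ge12$ and put
$\eps=P^{-A}$, $U=Se^{iP\Om}$. For large $N$ there are an integer $n\le P/\eps$, a point $z_0$
supported on a finite set independent of $N$, times $\tau_k\in[-P/4,P/4]$ and signs $\sigma_k$,
$0\le k<n$, such that every sequence $z_0,\dots,z_{n'}\in Z_N$, $n'\le n$, satisfying
\begin{equation}\label{rec}
\big|z_{k+1}-U\big(z_k+\sigma_ke^{-i\tau_k\Om}X_{\tilde F}(e^{i\tau_k\Om}z_k)\big)\big|\le\eps^{7/3}
\end{equation}
has the following properties:
\begin{itemize}
\item[(i)] $e^{i\tau_k\Om}z_k\in\eps\cO_N$ for $k\le\min(n',n-1)$, so that \eqref{rec} makes sense at each step;
\item[(ii)] if $n'=n$, then $|\Pi_{>N/2}z_n|\ge\eps^2$.
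\end{itemize}
\end{theorem}

We first treat the linear control problem which will govern the probe. Put $R^2=12\log N$ and
$Z_N^+=Z_N\cap Z^+$. Let $B^N_l$ be the Hermitian matrix on $Z_N^+$ with entries
$e^{-\delta^2/R^2}(B_l)_{ba}$. It is the compression to $Z_N^+$ of
\begin{equation}\label{gauss}
\frac{R}{2\sqrt\pi}\int_\R e^{-R^2t^2/4}\,e^{-it\Om}B_le^{it\Om}\,dt,
\end{equation}
so $\|B_l^N\|\le C$. As in \cite{Ne} we use a Lyapunov function. Ours is the Hilbert--Schmidt norm of
a density matrix.

\begin{lemma}\label{control}
There is a finite set $\mathcal J$ of basis vectors of $Z^+$, independent of $N$, with the following
property. Let $\lambda=N^{-3d-5}$, let $0<\mu\le\lambda$, and let $U$ be a diagonal unitary operator.
There are $n\le\lambda^{-4}/\mu$, $\zeta_0\in\mathcal J$ and $c_{k,l}\in[-1,1]$ such that the solution of
\[
\zeta_{k+1}=U\exp\Big(i\mu\sum_lc_{k,l}B_l^N\Big)\zeta_k
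\]
satisfies $|\Pi_{>N/2}\zeta_n|^2\ge N^{-5}$.
\end{lemma}

\begin{proof}
Let $\rho\ge0$ be a matrix on $Z_N^+$ with
\begin{equation}\label{dens}
\tr\rho=1,\qquad\|\rho\|\le1/n_0,\qquad\tr(\rho\Pi_{>N/2})\le N^{-5}.
\end{equation}
We fix $n_0$ so large that the first two conditions imply $|\tr(\rho\mathcal K)|\le1/4$. We claim that
\begin{equation}\label{noncomm}
\max_l\|[B_l^N,\rho]\|_{HS}\ge N^{-d-3}.
\end{equation}
Take the trace of \eqref{comm} against $\rho$. Replacing the operators by their compressions to
$Z_N^+$ changes the left side by at most
\[
C\sum_l\|\Pi_{>N}Y_l\rho^{1/2}\|_{HS}\le C\sum_l\|\Pi_{>N}Y_l\Pi_{\le N/2}\|+CN^2N^{-5/2}=o(1).
\]
Now average in $t$ as in \eqref{gauss}. The set $|t|>1$ has weight $O(N^{-3})$, and the compressed
commutators are $O(N^2)$ there. If $Y_l^N$ is the compression of $Y_l$, we obtain
\[
\tfrac12\le\Big|\sum_l\tr\big([\rho,B_l^N]Y_l^N\big)\Big|\le CN^{2+d/2}\max_l\|[B_l^N,\rho]\|_{HS},
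\]
which gives \eqref{noncomm}.

Let $\mathcal J$ consist of $n_0$ basis vectors, and let $\rho_0$ be $1/n_0$ times the projector on
their span. Suppose that the lemma fails. Then every convex combination $\rho$ of matrices obtained by
evolving $\rho_0$ for at most $\lambda^{-4}/\mu$ steps satisfies \eqref{dens}. So does $U^k\rho U^{-k}$
for every $k$.

Consider a block of $n_1=\lceil\lambda/\mu\rceil$ steps. With the controls $\pm c_{k,l}$, its propagator is
\[
U^{n_1}\big(\mathrm{Id}\pm iB+O(\lambda^2)\big),\qquad B=\mu\sum_{k<n_1}\sum_lc_{k,l}U^{-k}B_l^NU^k .
\]
By \eqref{noncomm}, the Hilbert--Schmidt norms of the matrices $[U^{-k}B_l^NU^k,\rho]$ add up to at
least $n_1N^{-d-3}$. These matrices have $O(N^{2d})$ real coordinates. Take the coordinate with the
largest sum of absolute values, and let the $c_{k,l}$ be its signs. Then
$\|[B,\rho]\|_{HS}\ge\lambda N^{-3d-4}=N\lambda^2$. The two images $\rho_\pm$ of $\rho$ therefore
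satisfy $\|\rho_+-\rho_-\|_{HS}\ge2\lambda^2$, and
\[
\big\|\tfrac12(\rho_++\rho_-)\big\|_{HS}^2=\|\rho\|_{HS}^2-\tfrac14\|\rho_+-\rho_-\|_{HS}^2
\le\|\rho\|_{HS}^2-\lambda^4 .
\]
Repeating this $\lfloor\lambda^{-4}\rfloor+1$ times takes fewer than $\lambda^{-4}/\mu$ steps and
gives a contradiction.
\end{proof}

Next we select the useful monomials by the choice of the times. For $p\in\cP$, a monomial is of
\emph{type $p$} if it equals $z_jz_a\bar z_b$ with $\om_j=\om_p$ and $\om_a,\om_b>\Lambda$.
Given $u\in\C^\cP$, we attach to it the weight
\[
w_\alpha=u_pg_p(\delta),\qquad g_p(\delta)=\delta\,e^{-\delta^2/R^2}\cosh\tfrac{\pi(\om_p+\delta)}2 .
\]
Its conjugate receives the conjugate weight. All other monomials have weight zero.

\begin{lemma}\label{filter}
Let $\eta\le1/N$ be a fixed negative power of $N$. There is $\kappa=N^{-C}$, with exponent independent
of $\eta$, such that the following holds if $P$ is a large enough power of $N$, depending on $\eta$.
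For all $\theta\in\T^3$ and $|u|\le N$ there is a random pair
$(t,\sigma)\in[-P/4,P/4]\times\{\pm1\}$ such that $\theta+t\om^*$ is within $\eta$ of $0$ in $\T^3$, and
\[
\mathbb E\big(\sigma e^{it\om_\alpha}\big)=\kappa w_\alpha+O(\eta)
\]
for all monomials on $Z_N$ of degree at most three.
\end{lemma}

\begin{proof}
Put $H=\eta^{-2}$, $\beta=H^{-d_1-1}$ and
\[
\cS_p=\{\om_p+\om_a-\om_b:\ \Lambda<\om_a,\om_b\le N,\ |\om_a-\om_b|\ge\eta\}.
\]

\emph{Separation.} Let $\ell\in\Z^3$, $|\ell|\le H$. We claim that if $\om_\alpha+\ell\cdot\om^*$ is within
$2\beta$ of $\cS_p$, then $\ell=0$ and $z^\alpha$ is of type $p$. Indeed, suppose that
\[
|\om_\alpha+\ell\cdot\om^*-\om_p-\om_a+\om_b|\le2\beta .
\]
This sum has at most nine terms. Group the equal frequencies not exceeding $\Lambda$. Each of these values is
separated from all other frequencies by a fixed gap, so by A1 its total coefficient vanishes.
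In particular $z^\alpha$ has a factor $z_j$ with $\om_j=\om_p$. What remains of the sum is $\om_b-\om_a$,
plus the signed frequencies above $\Lambda$ of at most two other factors of $z^\alpha$.

There is at least one such factor, since $|\om_a-\om_b|\ge\eta>2\beta$. If there is exactly one, or if there
are two with the same sign, the sum has three or four terms, and one of them has its sign opposite to all
the others. Its frequency must exceed each of the others by at least $c/2$, and A1 gives a contradiction.
So there are two such factors, with opposite signs. Then $z^\alpha$ is of type $p$ and contains no clock
variable, whence $\ell=0$.

\emph{The filter.} Let $\chi_p$ be the convolution of the indicator function of $\cS_p+[-\beta,\beta]$
with $(2\beta)^{-1}\mathbf 1_{[-\beta,\beta]}$. It equals $1$ on $\cS_p$ and vanishes at distance larger
than $2\beta$ from $\cS_p$. Define a real function $G$ through $\hat G(\xi)=\int G(t)e^{it\xi}dt$ by
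\[
\hat G(\xi)=\Gamma(\xi)+\overline{\Gamma(-\xi)},\qquad\Gamma(\xi)=\sum_pu_p\,g_p(\xi-\om_p)\chi_p(\xi).
\]
The inverse Fourier transforms of $\chi_p$ and $g_p$ are bounded by $C|\cS_p|\beta(1+\beta^2t^2)^{-1}$
and $N^Ce^{-t^2}$ respectively. Therefore
\begin{equation}\label{env}
|G(t)|\le N^C\beta(1+\beta^2t^2)^{-1},
\end{equation}
with an exponent independent of $\eta$.

Let $h\ge0$ be a smooth bump on $\T^3$ with mean $1$, obtained by rescaling a fixed one to the ball of radius
$\eta$. Then $|\hat h(\ell)|\le1$ and $\sum_{|\ell|>H}|\hat h(\ell)|=O(\eta^\infty)$. By A1,
\begin{equation}\label{equi}
\int_\R\frac{\beta\,h(\theta+t\om^*)}{1+\beta^2t^2}\,dt
=\pi\sum_\ell\hat h(\ell)e^{i\ell\cdot\theta}e^{-|\ell\cdot\om^*|/\beta}=\pi+o(1).
\end{equation}
So the signed measure $h(\theta+t\om^*)G(t)\,dt$ has total variation at most $N^C=:1/\kappa$, and we
may assume $\kappa\le1/N$. Its integral against $e^{it\om_\alpha}$ is
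\[
\sum_\ell\hat h(\ell)e^{i\ell\cdot\theta}\hat G(\om_\alpha+\ell\cdot\om^*)=w_\alpha+O(N\eta).
\]
Here we used the separation property, and the bound $g_p(\delta)=O(\eta)$ for $|\delta|<\eta$.

By \eqref{env}, restricting the measure to $|t|\le P/4$ costs $O(N^C\eta^{-3}/(\beta P))$, which is $O(\eta)$
for large $P$. Multiply the restricted measure by $\kappa$, draw $t$ according to its absolute value, and
let $\sigma$ be its sign. Put the missing probability on one time $|t|\le P/4$ with $h(\theta+t\om^*)>0$,
giving both signs equal weight. Such a time exists by \eqref{equi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Let $r$ be a negative power of $N$, fixed below. The exponents in $N^C$ will not depend on it.
Apply Lemma \ref{filter} with $\eta=r^3$, and Lemma \ref{control} with $\mu=\kappa\eps r$. Then
\begin{equation}\label{neps}
n\eps\le N^C/r,
\end{equation}
and we increase $P$ so that it exceeds the right side. In particular $\eps\le r^{12}$.

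Write $z_k=\eps U^k(z^*+y_k)$ and $y=(y^-,y^+)\in Z_\Lambda\times Z_N^+$. We define $z_0$ by taking
$y_0^-$ equal to $r$ on $\cP$ and zero elsewhere, and $y_0^+=r^{3/2}\zeta_0$. Draw the pairs
$(\tau_k,\sigma_k)$ independently according to Lemma \ref{filter}, where $\theta$ is the vector of phases
of $U^k$ on the clock modes and $u_p=\bar U_p^{\,k}\sum_lc_{k,l}u^l_p$. Denote the weights by
$w_{k,\alpha}$. We have
\begin{equation}\label{clock}
e^{i\tau_k\Om}U^kz^*=z^*+O(\eta).
\end{equation}
Consider the polynomials
\[
H_k(y)=\sum_{|\alpha|\le3}\sigma_ke^{i\tau_k\om_\alpha}\tilde F_\alpha\,(U^ky)^\alpha,\qquad
H^0_k(y)=\kappa\sum_{|\alpha|=3}w_{k,\alpha}\tilde F_\alpha\,(U^ky)^\alpha .
\]
The coefficients of $\mathbb EH_k-H_k^0$ are $O(N^C\eta)$. By Doob's inequality we can fix a realization in
which all partial sums of $\sum_k(H_k-\mathbb EH_k)$ have coefficients $O(N^C\sqrt n)$.

Now let $(z_k)$ satisfy \eqref{rec}, and assume by induction that
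\begin{equation}\label{boot}
|y_k^--y_0^-|\le r,\qquad|y_k^+|\le2r^{3/2}
\end{equation}
for $k<k_1$. For small $r$, this and \eqref{clock} imply (i) for those $k$. Taylor's formula gives
\[
y_{k+1}=y_k+\eps X_{H_k}(y_k)+O(\eps N^Cr^3+\eps^{4/3}).
\]
Since $|y_{k+1}-y_k|\le\eps N^C$, summation by parts bounds the partial sums of
$\eps\sum_kX_{H_k-\mathbb EH_k}(y_k)$ by $\eps N^C\sqrt n\,(1+n\eps)$. Set
$\tilde y_k=y_0+\eps\sum_{j<k}X_{H_j^0}(y_j)$. Using \eqref{neps} and $\eps\le r^{12}$, we obtain
\[
|y_k-\tilde y_k|\le N^Cr^2,\qquad k\le k_1 .
\]

The polynomial $H_k^0$ is linear in $y^-$ and quadratic in $y^+$. The first component of $X_{H_k^0}(y_k)$
is thus $O(N^Cr^3)$, and $|y_k^--y_0^-|\le N^Cr^2$ for $k\le k_1$. At $y^-=y_0^-$ the second component
equals $i\kappa r\tilde B_ky^+$, where $\tilde B_k=U^{-k}\big(\sum_lc_{k,l}B_l^N\big)U^k$. Therefore
\[
\tilde y^+_{k+1}=e^{i\mu\tilde B_k}\tilde y_k^++O(\eps N^Cr^3).
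\]
The propagators are unitary, so the errors simply add up:
\[
|y_k^+-r^{3/2}U^{-k}\zeta_k|\le N^Cr^2,\qquad k\le k_1 .
\]
Choose $r$ so small that $N^Cr^2\le N^{-3}r^{3/2}$. This proves \eqref{boot} for $k=k_1$, hence (i).
It also gives $|\Pi_{>N/2}z_n|\ge\frac12\eps r^{3/2}N^{-5/2}\ge\eps^2$.
\end{proof}

\section{Passages along the separatrices}\label{sep}

\subsection{The framework}

Rescaling the time and the metric, we take $m=1$. Let $(\varphi_j)$ be a real orthonormal basis, for the
normalized volume, with $-\Delta\varphi_j=\lambda_j^2\varphi_j$. We discard the countably many masses for
which some $\lambda_j$ equals $1$, and we set
\[
\cF=\{j:0<\lambda_j<1\},\qquad\cL=\{j:\lambda_j>1\},\qquad\om_j=(\lambda_j^2-1)^{1/2}\quad(j\in\cL).
\]
For $w=\sum_{\cL}w_j\varphi_j$ we use the coordinates $z_j=(\om_jw_j-iw_j')/\sqrt{2\om_j}$, where primes
denote time derivatives. The free flow is $z'=i\Om z$, with energy $E(z)=\sum\om_j|z_j|^2$.

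The saddles $q_e$ of $q''+f(q)=0$ are $0$ for $\phi^4$ and the multiples of $2\pi$ for sine-Gordon.
The separatrices leaving $q_e$ are $q_e+\sigma Q$, $\sigma=\pm1$, where
\[
\begin{array}{llll}
\phi^4:&Q=\sqrt2\sech t,&f''(Q)=6\sqrt2\sech t,&\gamma=3,\\[2pt]
\text{sine-Gordon}:&Q=4\arctan e^t,&f''(Q)=-2\sech t\tanh t,&\gamma=1.
\end{array}
\]
In both cases $f'(Q)=-1+2\gamma\sech^2t$. Moreover $Q=c_0e^t+O(e^{3t})$ as $t\to-\infty$, and
$Q=Q(+\infty)\pm c_0e^{-t}+O(e^{-3t})$ as $t\to+\infty$.

The potentials $2\gamma\sech^2t$ are the classical reflectionless P\"oschl--Teller potentials. Put
$J(\om,T)=\om^2+3i\om T+1-3T^2$ if $\gamma=3$, and $J(\om,T)=\om+iT$ if $\gamma=1$.
Direct substitution shows that
\[
e_\om(t)=e^{i\om t}\,\frac{J(\om,\tanh t)}{J(\om,-1)}\qquad\text{solves}\qquad e''+(\om^2+2\gamma\sech^2t)e=0 .
\]
We have $\bar e_\om=e_{-\om}$. Up to $O(e^{-2|t|})$, this function equals $e^{i\om t}$ near $-\infty$ and
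$S(\om)e^{i\om t}$ near $+\infty$, where $S(\om)=J(\om,1)/J(\om,-1)$ has modulus one. We take
$S=S(\Om)$ and define the Melnikov potential
\begin{equation}\label{Mel}
F(z)=\frac16\int_\R f''(Q(t))\Big\la\Big(\sum_{j\in\cL}
\frac{z_je_{\om_j}(t)+\bar z_j\bar e_{\om_j}(t)}{\sqrt{2\om_j}}\,\varphi_j\Big)^3\Big\ra\,dt .
\end{equation}
Hypothesis A0 follows from Weyl's law and the bound $\|\varphi_j\|_{L^\infty}\le C\lambda_j^{d/2}$.

\subsection{The shadowing result}

Let $W$ be spanned by the constants, the modes of $\cF$, and the fixed finite set of modes supporting
the point $z_0$ of Theorem \ref{transfer}.

\begin{proposition}\label{shadow}
Assume that A1--A3 hold. In Theorem \ref{transfer} take $A$ large enough, and then let $s$ be large
enough, both depending only on $d$ and $d_1$. For large $N$ there is a solution of \eqref{NLW}, with datum
in $W\times W$ of $H^s\times H^{s-1}$ norm at most $1/N$, for which $\cN_s$ reaches $N$ within time $(n+1)P$.
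\end{proposition}

\begin{proof}
We take $-P$ as the initial time and argue by contradiction. By the continuation criterion in
$H^s\times H^{s-1}$, all the solutions in question then exist on $[-P,nP]$ and satisfy $\cN_s\le N$.
We write $O_*(x)$ for $O(P^Cx)$, with $C$ independent of $A$ and $s$. We choose $A$ so large that the
finitely many factors $P^C$ below are at most $\eps^{-1/1000}$. Note that $\log(1/\eps)=o(P)$.

\smallskip
\emph{Step 1: a finite dimensional model.}
Write $u=q+v+w+u_h$, where $q=\la u\ra$, $v$ contains the modes of $\cF$, $w$ those of $Z_N$, and $u_h$ the
others. For large $s$ we have $\|u_h\|_{L^\infty}\le CN^{d+1-s}\le\eps^4$. Define $R_0,R_1,R_2$ by
\begin{align}
q''+f(q)+\tfrac12f''(q)\la w^2\ra+\tfrac16f'''(q)\la w^3\ra&=R_0,\label{eq}\\
w''+(-\Delta+f'(q))w+\tfrac12f''(q)\Pi_{\le N}(w^2)&=R_1,\label{ew}\\
v''+(-\Delta+f'(q))v&=R_2.\label{ev}
\end{align}
Suppose that $|z|\le C\eps$, $|v|\le C\eps^{1.99}$ and, in the $\phi^4$ case, $|q|\le C$.
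Taylor's formula and $\la vw\ra=0$ then give
\begin{equation}\label{trueR}
R_0=O_*(\eps^{3.98}),\qquad R_1=O_*(\eps^{2.99}),\qquad R_2=O_*(\eps^2).
\end{equation}

Near a saddle put $x_\pm=\frac12(q-q_e\pm q')$. We consider the data with $q_e=0$, $x_-=0$ and
$z=e^{-iP\Om}z_0$. The remaining coordinates $\varpi=(x_+,v,v')$ range over the cube
$\Sigma_0=[-\eps,\eps]^{1+2|\cF|}$. All these data have size $O(\eps)$.

The true solutions define continuous functions $R_i(t,\varpi)$. Retract $R_0,R_1,R_2$ radially onto the
balls of radii $\eps^{3.9}$, $\eps^{2.9}$, $\eps^{1.99}$ respectively, and call the results $\tilde R_i$.
The \emph{model} is the system \eqref{eq}--\eqref{ev} with the given forces $\tilde R_i(t,\varpi)$ and the
same data. Its first two equations are closed. Steps 2--4 concern these two equations.

\smallskip
\emph{Step 2: near a saddle.}
Put $\nu=\eps^{0.95}$. While $|x_+|\le\nu$, $|x_-|\le2\nu$ and $|z|\le C\eps$, we have
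\begin{equation}\label{box}
x_\pm'=\pm x_\pm+O(\nu^3),\qquad z'=i\Om z+O_*(\eps^{2.9}).
\end{equation}
During a time $2P$, the variable $z$ therefore follows the free flow up to $O_*(\eps^{2.9})$. An exit can
only occur through $x_+=\pm\nu$, and it is transversal. So the exit time, capped at $2P$, is continuous, and
the exit side is locally constant below the cap. Two more consequences of \eqref{box} will be used:
\begin{itemize}
\item if $|x_+|\ge\eps^{2.6}$ on entry, the exit occurs within time $3\log(1/\eps)$, on the side given by the sign of $x_+$;
\item after a stay of length at least $P/5$, we have $x_-=O(\nu^3)$.
\end{itemize}

\smallskip
\emph{Step 3: one passage.}
Suppose that an exit occurs with $x_+=\sigma\nu$, $x_-=O(\nu^3)$ and $z=O(\eps)$. Define $L$ by
$c_0e^{-L}=\nu$, and shift the time so that the exit takes place at $t=-L$. We call $t=0$ the center of
the passage. Put $\zeta=e^{iL\Om}z(-L)$. We claim that
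\begin{equation}\label{kick}
z(L)=Se^{iL\Om}\big(\zeta+\sigma X_F(\zeta)\big)+O_*(\eps^{2.9}),
\end{equation}
and that at time $L$, in the coordinates of the next saddle,
\begin{equation}\label{split}
x_-=\pm\nu(1+o(1)),\qquad x_+=O(\eps),\qquad-2x_+x_-=\sigma\dot F(\zeta)+O(\eps^{3.8}),
\end{equation}
where the sign of $x_-$ depends only on $\sigma$.

Let $\tilde q=q-q_e-\sigma Q$, and make the bootstrap assumptions $|\tilde q|\le\eps$, $|z|\le C\eps$.
Since $e^{-|t|}\ge\nu/c_0$, equation \eqref{eq} gives
\[
\tilde q''+f'(Q)\tilde q=O_*(\eps^2)e^{-|t|}.
\]
The homogeneous equation has the solution $Q'=O(e^{-|t|})$ and a second solution which is $O(e^{|t|})$.
The data at $-L$ are $O(\nu^3)$. Variation of constants yields
\begin{equation}\label{dev}
|\tilde q|+|\tilde q'|\le C\nu^2e^{-|t|}+O_*(\eps^2)e^{|t|}=o(\eps).
\end{equation}
It follows that $f'(q)-f'(Q)=O(e^{-|t|}|\tilde q|)=O(\nu^2)$ and $f''(q)-\sigma f''(Q)=O(\eps)$.

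Write $\sqrt{2\om_j}\,(w_j,w_j')=2\operatorname{Re}\big(\zeta_j(t)(e_{\om_j},e_{\om_j}')\big)$.
This change of variables and its inverse are uniformly bounded, and \eqref{ew} becomes
\[
\zeta_j'=\frac{i\sigma}2f''(Q)\,\frac{\bar e_{\om_j}}{\sqrt{2\om_j}}\,\la w^2\varphi_j\ra+O_*(\eps^{2.9}),
\qquad\zeta(-L)=\zeta+O(\nu^2\eps).
\]
So $\zeta(t)=\zeta+O_*(\eps^2)$, which closes the bootstrap. Inserting this in the right side and
integrating gives \eqref{kick}. The first two assertions of \eqref{split} follow from \eqref{dev}.

For the last one, consider
\[
\mathcal H=\tfrac12q'^2+\int_0^qf+E(z)+\tfrac12(f'(q)+1)\la w^2\ra+\tfrac16f''(q)\la w^3\ra .
\]
We have $\mathcal H'=\tilde R_0q'+\la\tilde R_1w'\ra=O_*(\eps^{3.9})$, and
$\mathcal H=-2x_+x_-+E(z)+O(\nu^4)$ at $t=\pm L$. At $t=-L$ the product $x_+x_-$ is $O(\nu^4)$. By
\eqref{kick}, $E$ changes by $-\sigma\dot F(\zeta)+O_*(\eps^{3.9})$. As $\nu^4=\eps^{3.8}$, this
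proves \eqref{split}.

\smallskip
\emph{Step 4: following the itinerary.}
We construct closed sets $\Sigma_0\supset\dots\supset\Sigma_n$, and continuous functions $t_k,z_k$ on
$\Sigma_k$, with the following properties.
\begin{itemize}
\item[(a)] We have $kP-\frac32P\le t_k\le kP-\frac12P$. At time $t_k$ the model has made $k$ passages, and
$x_+=O(\eps)$, $|x_-|\le\frac32\nu$, $z=e^{i(t_k-kP)\Om}z_k$.
\item[(b)] The sequence $z_0,\dots,z_k$ satisfies \eqref{rec}.
\item[(c)] Every path in $\Sigma_0$ joining the two faces $x_+=\pm\eps$ has a subpath in $\Sigma_k$ at whose
ends $x_+(t_k)$ has opposite signs and modulus at least $\eps^{2.6}$.
\end{itemize}
This holds for $k=0$ with $t_0=-P$. Assume it for some $k<n$. By Theorem \ref{transfer}(i),
$\hat z=e^{i\tau_k\Om}z_k$ lies in $\eps\cO_N$. Let $t_c$ be the next exit time plus $L$, and put
\[
\vartheta=t_c-kP-\tau_k-\tau(\hat z).
\]
Let $\Sigma_{k+1}\subset\Sigma_k$ be the closed set where the exit side is $\sigma_k$ and
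$|\vartheta|\le\eps^{1/2}$. On this set put $t_{k+1}=t_c+L$, and define $z_{k+1}$ by (a).
The stay near the saddle lasts at least $P/5$, so Step 3 applies, with
\[
\zeta=e^{i(\tau(\hat z)+\vartheta)\Om}\hat z+O_*(\eps^{2.9}).
\]
By \eqref{kick} and \eqref{red}, the left side of \eqref{rec} is $O_*(\eps^{5/2})$. This proves (a) and (b).

To prove (c), follow the subpath in $\Sigma_k$ from the end where $x_+$ has the sign $\sigma_k$. There the exit
is fast and $\vartheta<-1$. At the other end the exit is on the other side. By Step 2, the exit time must
reach its cap, where $\vartheta>1$, before the side can change. So there is a subpath in $\Sigma_{k+1}$
along which $\vartheta$ goes from $-\eps^{1/2}$ to $\eps^{1/2}$. By \eqref{crit}, at its two ends $\dot F(\zeta)$
has opposite signs and modulus at least $c\eps^{3.5}$. By \eqref{split}, $x_+(t_{k+1})$ then has opposite
signs and modulus at least $c\eps^{2.55}$.

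\smallskip
\emph{Step 5: the other hyperbolic modes.}
This step is void if $\cF=\emptyset$. For $\varpi\in\Sigma_n$, extend $f'(q)$ by $-1$ and $\tilde R_2$ by $0$
outside $[-P,t_n]$. If $t_c^k$ are the centers of the passages, then
\[
f'(q(t))=-1+2\gamma\sum_k\sech^2(t-t_c^k)+o(1)
\]
uniformly on $\R$, and the centers are at least $P/3$ apart. The eigenvalues of
$-\partial_t^2-2\gamma\sech^2t$ belong to $\{-1,-4\}$. For $j\in\cF$, the operator
$\partial_t^2+\lambda_j^2-1+2\gamma\sech^2t$ thus has a Green function bounded by $Ce^{-c|t-t'|}$.

For each source time $t'$, use this Green function translated to the nearest center. This gives a right
inverse of the operator in \eqref{ev}, up to an error of norm $o(1)$ on $L^\infty(\R)$. A Neumann series
produces a solution $\tilde v$ with force $\tilde R_2$ and $|\tilde v|+|\tilde v'|\le C\eps^{1.99}$. By dominated
convergence, $\Psi(\varpi)=(\tilde v,\tilde v')(-P)$ is continuous on $\Sigma_n$. Extend it continuously to
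$\Sigma_0$ with the same bound.

We now use the cutting argument of \cite{PZ}. Let $\Psi_0=\mp\operatorname{dist}(\cdot,\Sigma_n)$, with the minus
sign exactly on the components of $\Sigma_0\setminus\Sigma_n$ which meet the face $x_+=-\eps$. This function is
continuous. It is nonpositive on that face and, by (c), nonnegative on the opposite one. Each component of
$(v,v')-\Psi(\varpi)$ has opposite signs on the corresponding pair of faces. The Poincar\'e--Miranda theorem gives
a common zero $\varpi$. It lies in $\Sigma_n$, and for this parameter the model has $v=\tilde v$.

\smallskip
\emph{Step 6: conclusion.}
For this $\varpi\in\Sigma_n$, the model coincides with the true solution as long as the retractions are
inactive. While they coincide, \eqref{trueR} shows that the $R_i$ lie strictly inside their balls. So they
coincide on all of $[-P,t_n]$. Theorem \ref{transfer}(ii) gives $|\Pi_{>N/2}z(t_n)|\ge\eps^2$. Hence
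$\cN_s(t_n)\ge cN^{s-1/2}\eps^2>N$ if $s$ is large, a contradiction.
\end{proof}

\section{Application to the two equations}\label{app}

We assume A1, which is proved for almost every mass in Appendix \ref{nonres}, and we check A2 and A3
for the potential \eqref{Mel}.

We identify $Z$ with a subspace of $L^2(M;\C)$ and extend $\Om$ by the identity on its finite dimensional
complement. We use the following standard facts, for which see \cite{So}. The operator $\Om$ is a
pseudodifferential operator of order one with principal symbol $|\xi|$. A symbol of order $k$ on $\R$, applied to
$\Om$, gives an operator in $\Psi^k$. Conjugation by $e^{it\Om}$ preserves $\Psi^k$, uniformly for $|t|\le1$
(Egorov's theorem). Multiplying the matrix entries of $B\in\Psi^k$ by $\delta$ gives $[B,\Om]\in\Psi^k$,
and acts on the principal symbol as $iX$.

\subsection{The three wave coefficients}

The coefficients of $F$ involve
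\[
V(\om,\om',\om'')=\int_\R f''(Q)\,e_\om e_{\om'}e_{\om''}\,dt .
\]
Each function $\sech t\,\tanh^kt$ is a combination of derivatives of $\sech t$. Its Fourier transform at $\xi$
is thus $\pi\sech(\pi\xi/2)$ times a polynomial, which equals $1$, $i\xi$, $(1-\xi^2)/2$ for $k=0,1,2$.
With $\xi=\om+\om'+\om''$, it follows that $V$ is $\sech(\pi\xi/2)$ times a rational function, and that
\begin{equation}\label{Vb}
|V(\om,\om',\om'')|\le C(1+|\xi|)^Ce^{-\pi|\xi|/2}.
\end{equation}
For $p\in\cL$, let $D_p$ be the operator on $Z$ with entries
\[
(D_p)_{ba}=\delta\cosh\tfrac{\pi(\om_p+\delta)}2\,\partial_{z_p}\partial_{z_a}\partial_{\bar z_b}F
=\delta\cosh\tfrac{\pi(\om_p+\delta)}2\,
\frac{V(\om_p,\om_a,-\om_b)}{\sqrt{8\om_p\om_a\om_b}}\,\la\varphi_p\varphi_a\varphi_b\ra .
\]

\begin{lemma}\label{pdo}
The operator $D_p$ belongs to $\Psi^{-1}$. Its principal symbol is $\mathfrak c(\om_p)\,b_{\varphi_p}$, where
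$b_\psi$ is given by \eqref{symb} and $\mathfrak c(\om)$ is a nonzero constant times $\om^{-1/2}/J(\om,-1)$.
\end{lemma}

\begin{proof}
Write $e_\om=e^{i\om t}\big(1+\sum_{k\le2}r_k(\om)\tanh^kt\big)$, where the $r_k$ are symbols of order $-1$.
Expand $e_{\om_a}$ and $e_{-\om_b}$ in this way. The hyperbolic cosine cancels the hyperbolic secant. So
$D_p$ is a finite sum of operators with entries
$h_1(\om_b)\mathfrak p(\delta)\la\varphi_p\varphi_a\varphi_b\ra h_2(\om_a)$, where $\mathfrak p$ is a polynomial
and $h_1,h_2$ are symbols of order at most $-1/2$. These operators are in $\Psi^{-1}$, and those containing a
factor $r_k$ are in $\Psi^{-2}$.

The remaining term comes from $\int f''(Q)e_\om e^{i\delta t}dt$ with $\om=\om_p$. Put $\xi=\om+\delta$.
Up to a nonzero constant and the factor $\sech(\pi\xi/2)/J(\om,-1)$, this integral equals
\begin{align*}
\om^2-3\om\xi+1-\tfrac32(1-\xi^2)&=-\tfrac12(\lambda_p^2-3\delta^2)&&\text{for }\phi^4,\\
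\om\xi+\tfrac12(1-\xi^2)&=\tfrac12(\lambda_p^2-\delta^2)&&\text{for sine-Gordon}.
\end{align*}
Replacing $\delta$ by $iX$ in $\delta(\lambda_p^2-\gamma\delta^2)$ gives the result.
\end{proof}

The next lemma is the only place where the case $\gamma=d=1$ is excluded.

\begin{lemma}\label{span}
\begin{itemize}
\item[(i)] At every point of $T^*M\setminus0$, the differentials $db_\psi$, $\psi\in C^\infty(M;\R)$, span the
cotangent space.
\item[(ii)] Let $\psi_1,\dots,\psi_k\in C^\infty(M;\R)$ and $\Lambda_0>0$. There are finitely many real
eigenfunctions, with distinct eigenvalues larger than $\Lambda_0$, such that {\rm(i)} still holds when $\psi$
ranges over their linear combinations orthogonal to $\psi_1,\dots,\psi_k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By homogeneity we may use normal coordinates in which the point is $x=0$, $\xi=(1,0,\dots,0)$.
The Euclidean expression of the symbol is
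\[
|\xi|^{-1}\big(-\partial_{\hat\xi}\Delta\psi+\gamma\,\partial_{\hat\xi}^3\psi\big),\qquad\hat\xi=\xi/|\xi| .
\]
It gives the exact value of $db_\psi$ when $\psi$ is a quartic monomial near $0$, and the exact value of its
$d\xi$ part when $\psi$ is a cubic monomial.

Let $d\ge2$ and $j\ge2$. The monomials $x_1^2x_2^2$ and $x_1x_j^3$ give $-4\,dx_1$ and $-6\,dx_j$. Modulo
these, $x_1x_2^2$ and $x_j^3$ give $2\,d\xi_1$ and $-6\,d\xi_j$. If $d=1$, the symbol near our point is
$(\gamma-1)\psi'''(x)/\xi$, and we use $x^4$ and $x^3$.

(ii) The finite sums of eigenfunctions which lie in the span of the $\psi_i$ form a finite dimensional space.
After increasing $\Lambda_0$, orthogonality to them is automatic. Passing to a complement, we may assume that
no nontrivial combination of the $\psi_i$ is a finite sum of eigenfunctions.

Let $\mathcal M$ be the compact manifold of triples $(\varrho,\mathsf v,\mathsf t)$, where $\varrho\in S^*M$ and
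$(\mathsf v,\mathsf t)$ is a unit vector of $T_\varrho(T^*M)\times\R^k$. Each triple defines a distribution
\[
\psi\longmapsto db_\psi(\mathsf v)-\sum_i\mathsf t_i\la\psi\psi_i\ra .
\]
If $\mathsf v\neq0$, the first term is nonzero by (i) and is supported at a point, so the distribution is not smooth.
If $\mathsf v=0$, it is a nontrivial combination of the $\psi_i$. In both cases it is nonzero on infinitely many
eigenspaces. By compactness there are distinct eigenspaces $E_1,\dots,E_l$ above $\Lambda_0$ such that each of
these distributions is nonzero on more than $\dim\mathcal M$ of them.

The tuples in $E_1\times\dots\times E_l$ annihilated by a given distribution thus satisfy more than
$\dim\mathcal M$ independent linear conditions, which locally depend smoothly on the triple. The union of these
sets over $\mathcal M$ has measure zero. Choose a tuple with nonzero entries outside this union.

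Suppose that $db_\psi(\mathsf v)=0$ for all combinations $\psi$ of these entries which are orthogonal to the $\psi_i$.
By linear algebra there is $\mathsf t$ such that $db_\psi(\mathsf v)=\sum\mathsf t_i\la\psi\psi_i\ra$ on their whole span.
By the choice of the tuple, this forces $\mathsf v=0$.
\end{proof}

\subsection{Choice of the clock}

By Lemma \ref{span} there is $p\in\cL$ with $b_{\varphi_p}\ne0$. Then $D_p$ is not smoothing, so it has
nonzero entries $(b,a)$ with $\om_a$ and $\om_b$ both arbitrarily large. For such an entry $\delta\ne0$, so the
frequencies $\om_p,\om_a,\om_b$ are distinct. By A1, $\om_p+\delta\ne0$. Let $G$ be the restriction of $\dot F$ to
these three modes. It is a real cubic form on $\C^3=\R^6$ which contains the monomial $z_pz_a\bar z_b$.

If $\om=\om_a$ is large, $G$ is not the cube of a real linear form. Indeed such a form would involve $z_a$.
Comparing the coefficients of $z_a^3$ and $z_a^2\bar z_a$ would give
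\[
|V(\om,\om,-\om)|=3\,|V(\om,\om,\om)|\neq0 .
\]
This is impossible for large $\om$, because the two sides are moduli of rational functions multiplied by
$\sech(\pi\om/2)$ and $\sech(3\pi\om/2)$ respectively.

Factor $G$ into irreducible real polynomials. The common zeros of two coprime polynomials form a set of dimension
at most four, so the orbits of $e^{it\Om}$ which meet it form a null set. We can therefore choose an orbit on which
$G\not\equiv0$, and which contains
\begin{itemize}
\item no common zero of two distinct irreducible factors, and
\item no common zero of $G_1$ and $\dot G_1$, for any irreducible factor $G_1$ which does not divide $\dot G_1$.
\end{itemize}
On this orbit $F$ is quasi periodic and not constant, so $G$ changes sign at some point $z^*$. A factor $G_1$ of odd
multiplicity changes sign there. Since $G$ is not a cube, this multiplicity is one. If $G_1$ divided $\dot G_1$, then
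$\dot G_1$ would be a constant multiple of $G_1$, and $G_1$ could not change sign. Hence $\dot G_1(z^*)\ne0$, and
the other factors do not vanish at $z^*$. Thus $\dot F(z^*)=0\ne\ddot F(z^*)$, which is A2.

\subsection{Choice of the pumps}

Put $\Phi(t,z)=F(e^{it\Om}z)$, so that $\tilde F(z)=\Phi(\tau(z),z)$. Put
\[
\mathsf s_j=\partial_{z_j}\tau(z^*)=-\partial_{z_j}\dot F(z^*)/\ddot F(z^*).
\]
By \eqref{Vb}, $\mathsf s_j$ is a sum, over pairs $j',j''$ of clock modes, of terms
$h_{j'j''}(\om_j)\la\varphi_{j'}\varphi_{j''}\varphi_j\ra$ with $|h_{j'j''}(\om)|\le C\om^Ce^{-\pi\om/2}$.
Since $\varphi_{j'}\varphi_{j''}$ is smooth,
\begin{equation}\label{sj}
\mathsf s_j=O(\om_j^{-\infty}e^{-\pi\om_j/2}).
\end{equation}
The same bound holds for every derivative of $\Phi$ at $(0,z^*)$ taken once in $z_j$ or $\bar z_j$, and otherwise
in $t$ or in fixed modes. In particular the two functions
\[
\psi_\pm=\sum_{j\in\cL}\frac{\mathsf s_j\,e^{\pm\pi\om_j/2}}{\mathfrak c(\om_j)}\,\varphi_j
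\]
are smooth. They do not depend on the choice of basis in the eigenspaces above the clock.

Apply Lemma \ref{span}(ii) to the real and imaginary parts of $\psi_\pm$, with $\Lambda_0$ above the eigenvalues of the
clock. Normalize the resulting eigenfunctions and take them as elements $\varphi_p$, $p\in\cP$, of our basis. Let
$\psi^l=\sum_p\mathsf a^l_p\varphi_p$ be a basis of the admissible combinations, and put
$u_p^l=\mathsf a_p^l/\mathfrak c(\om_p)$. The orthogonality conditions say that
\begin{equation}\label{cancel}
\sum_{p\in\cP}u_p^l\,\mathsf s_p\cosh\tfrac{\pi(\om_p+\delta)}2=0\qquad\text{for all }\delta .
\end{equation}

We now compute \eqref{Al}. The identity $\partial_t\Phi(\tau(z),z)=0$ and its first derivative remove the second and
third derivatives of $\tau$ from the chain rule. For $\om_a,\om_b>\Lambda$ we obtain
\begin{align*}
\partial_{z_p}\partial_{z_a}\partial_{\bar z_b}\tilde F(z^*)
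&=(\partial_{z_p}+\mathsf s_p\partial_t)(\partial_{z_a}+\mathsf s_a\partial_t)
(\partial_{\bar z_b}+\bar{\mathsf s}_b\partial_t)\Phi(0,z^*)\\
&=\partial_{z_p}\partial_{z_a}\partial_{\bar z_b}F
+\mathsf s_p\,\partial_t\partial_{z_a}\partial_{\bar z_b}\Phi(0,z^*)
+O\big((\om_a\om_b)^{-\infty}e^{-\pi(\om_a+\om_b)/2}\big).
\end{align*}
In \eqref{Al} the second term cancels by \eqref{cancel}, and the third gives a smoothing operator. By
Lemma \ref{pdo}, $B_l$ belongs to $\Psi^{-1}$ and has principal symbol $b_l=2b_{\psi^l}$.

The Hamiltonian vector fields $H_{b_l}$ span the tangent space at every point of $T^*M\setminus0$. So there are real
symbols $y_l$, homogeneous of degree two, with
\[
\sum_ly_lH_{b_l}=\frac1d\,\xi\cdot\partial_\xi .
\]
Taking the divergence for the Liouville measure gives $\sum_lH_{b_l}y_l=1$. Let $Y_l$ be the compression to $Z^+$ of a
symmetric operator in $\Psi^2$ with principal symbol $y_l$. Then $\sum_li[B_l,Y_l]-\mathrm{Id}$ has order $-1$, hence is
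compact. By Egorov's theorem the derivative of $e^{-it\Om}B_le^{it\Om}$ is bounded in $\Psi^{-1}$ for $|t|\le1$.
This proves \eqref{comm}.

Finally, $Y_l$ and its iterated commutators with $\Om$ have order two. So $\|Y_l\Pi_{\le N}\|\le CN^2$ and
$|(Y_l)_{ba}|\le C_k\om_a^2|\delta|^{-k}$ for all $k$. With Weyl's law, this gives
$\|\Pi_{>N}Y_l\Pi_{\le N/2}\|\to0$. Hypothesis A3 holds.

\subsection{Proof of Theorem \ref{main}}

For almost every $m$, Hypotheses A0--A3 hold with $d_1$ depending only on $d$. Apply Proposition \ref{shadow} with
$N=K^2$, and let $s_0=s$. The time $(n+1)P$ is bounded by a power of $N$ whose exponent depends only on $d$.
Undoing the rescaling changes times and norms by constant factors, which are absorbed for large $K$.
The solution is smooth by persistence of regularity. \qed

\appendix
\section{Non resonance for almost every mass}\label{nonres}

We prove A1 by the method of Delort and Szeftel \cite{DS}. We include the argument because the integer coefficients
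are allowed to be large.

Let $x_j$ be the eigenvalues of $-\Delta$ before rescaling, and put $\mu=m^2$, so that
$\om_j=m^{-1}(x_j-\mu)^{1/2}$. It suffices to consider $\mu$ in a compact interval $I\subset(0,\infty)$ containing no
eigenvalue. If a combination as in A1 is admissible for some $\mu\in I$, then $x_{j_i}\le CH^2$ for all $i$, and
$|x_{j_1}-x_{j_i}|\ge c/H$ for $i\ne1$. By Weyl's law there are $O(H^{9d+9})$ such combinations. Fix one and put
\[
\mathcal R(\mu)=\sum_{i=1}^lk_i(x_{j_i}-\mu)^{1/2},\qquad y_i=(x_{j_i}-\mu)^{-1}.
\]
For $r\ge1$, the derivative $\mathcal R^{(r)}$ is a nonzero constant times $\sum_ik_iy_i^{r-1/2}$. Expanding the
polynomial $\prod_{i\ge2}(y-y_i)$, we see that
\[
k_1y_1^{1/2}\prod_{i\ge2}(y_1-y_i)
\]
is a linear combination of $\mathcal R',\dots,\mathcal R^{(l)}$ with bounded coefficients. Since
$y_1^{1/2}\ge c/H$ and $|y_1-y_i|\ge cH^{-5}$, we get
\[
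\max_{1\le r\le9}|\mathcal R^{(r)}(\mu)|\ge cH^{-41},\qquad\mu\in I .
\]
The derivatives of orders $1$ to $10$ are $O(H)$. So $I$ splits into $O(H^{42})$ intervals, on each of which one
fixed derivative of order at most nine has modulus at least $cH^{-41}$.

Recall the sublevel set estimate: if $|\mathcal R^{(r)}|\ge\lambda$ on an interval, then $\{|\mathcal R|\le t\}$ has measure at
most $C_r(t/\lambda)^{1/r}$ there. For $D>41$, the set of $\mu\in I$ for which some combination satisfies
$|\mathcal R(\mu)|\le H^{-D}$ therefore has measure
\[
O\big(H^{9d+9}\,H^{42}\,H^{(41-D)/9}\big).
\]
This is summable over the integers $H$ when $D$ is large in terms of $d$. The Borel--Cantelli lemma gives A1 for
almost every $m$, with $d_1=D+1$.

\end{document}
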